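\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Volumes of divisors and the degree of the Jacobian locus]
{Volumes of divisors on the moduli space of curves and the degree of the Jacobian locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large genus asymptotics of the degree $\int\lam^{3g-3}$ of the Jacobian locus and of the canonical volume of the moduli space of curves. More precisely, for every divisor class $12\lam-\sum b_i\delta_i$ on $\Mbar_g$ with bounded non-negative coefficients, we prove that its volume, divided by the Weil-Petersson degree $\int\kappa^{3g-3}$, converges to an explicit entire function of $b_0$. The class need not be nef. The proof passes from genus $g$ to genus $g-1$ with two marked points, and identifies the sine curve of Mirzakhani's recursion with a Fredholm determinant of the curvature of the universal curve.
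\end{abstract}

\subjclass[2020]{Primary: 14H10, 14H42; Secondary: 14C20, 32A25, 32G15}
\keywords{Jacobian locus; canonical volume; Weil-Petersson volume; Bergman kernel; random hyperbolic surface}

\maketitle
\tableofcontents

\section{Introduction and the main results}

The \textbf{volume} of a divisor is the first number that measures the size of its ring of sections. For a divisor $D$ on a complex projective variety of dimension $d$, it is defined by
$$
\vol(D)=\limsup_{k\to\infty}\frac{h^0(kD)}{k^d/d!}.
$$
If $D$ is nef, then the volume is the intersection number $D^d$. Otherwise it depends on the base loci of all multiples of $D$, and it is seldom known.

In this paper we compute volumes on the moduli space $\Mbar_g$ of stable curves, asymptotically as $g\to\infty$. We denote by $\lam$ the Hodge class, by $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ the boundary classes, and by $\delta$ their sum. The class $\kappa=12\lam-\delta$ is ample. Two problems of different origins turn out to be special cases of one formula, so we describe them first.

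\subsection{The degree of the Jacobian locus}

The Schottky problem asks for a description of the locus of Jacobians among principally polarized abelian varieties. The basic numerical invariant of this locus is its \textbf{degree} with respect to the bundle of Siegel modular forms, that is, the Hodge integral
\begin{equation}\label{eq:degree}
\int_{\Mbar_g}\lam^{3g-3}.
\end{equation}
Faber \cite{Fab} gave an algorithm for this number and evaluated it in low genus. Grushevsky \cite{Gru} expressed through it the degree of the Jacobian locus under the map given by theta constants. He obtained an upper bound, which he applied to an effective form of the Schottky problem. To our knowledge, the asymptotic behavior of \eqref{eq:degree} has remained undetermined.

\subsection{The canonical volume}

For $g\ge4$ the canonical class of the coarse moduli space is
\begin{equation}\label{eq:K}
K=13\lam-2\delta-\delta_1 ,
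\end{equation}
and the sections of its multiples extend to pluricanonical forms on any resolution \cite{HMu}. Hence the \textbf{canonical volume} $\vol(K)$ is the birational invariant that gives the growth of the plurigenera. It is positive for $g\ge22$ by the work of Harris-Mumford, Eisenbud-Harris and Farkas-Jensen-Payne \cite{HMu,EH,FJP}, while it vanishes for $g=16$ \cite{FV}. These proofs of positivity exhibit one effective divisor of small slope, and do not determine the size of $\vol(K)$. The difficulty is that $K$ is not nef and no minimal model of $\Mbar_g$ has been described.

\subsection{Weil-Petersson volumes and the sine curve}

The class whose volume is well understood is $\kappa$. In terms of the Weil-Petersson volume $V_g$, the theorem of Mirzakhani and Zograf \cite{MZ} reads
\begin{equation}\label{eq:kappa}
\int_{\Mbar_g}\kappa^{3g-3}=\frac{(3g-3)!}{(2\pi^2)^{3g-3}}\,V_g,
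\qquad
V_g\sim C_{MZ}\,\frac{(2g-3)!\,(4\pi^2)^{2g-3}}{\sqrt g},
\end{equation}
where $C_{MZ}>0$ is a universal constant. It is derived from Mirzakhani's recursion, which is the topological recursion of a sine curve \cite{EO}. This curve enters our formulas through the entire functions
\begin{equation}\label{eq:SLambda}
S(y)=\frac{\sinh(\pi\sqrt y)}{\pi\sqrt y}=\prod_{j\ge1}\Big(1+\frac{y}{j^2}\Big),
\qquad
\Lambda(t)=\pi^2\int_0^tS(u)^2\,du .
\end{equation}

\subsection{The main result}

\begin{thm}[Main Theorem]\label{thm:main}
Fix $M>0$. As $g\to\infty$, we have
$$
\frac{\vol\big(12\lam-\sum_{i=0}^{\lfloor g/2\rfloor}b_i\delta_i\big)}{\int_{\Mbar_g}\kappa^{3g-3}}
=e^{-\Lambda(b_0-1)}+o(1),
$$
uniformly for all real coefficients $0\le b_i\le M$.
\end{thm}

The two problems above correspond to $b_0=0$ and $b_0=24/13$.

\begin{cor}\label{cor:main}
The degree of the Jacobian locus satisfies
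\begin{equation}\label{eq:cor1}
\int_{\Mbar_g}\lam^{3g-3}\sim
\exp\left(\int_0^{2\pi}\frac{1-\cos\theta}{\theta}\,d\theta\right)
\frac{(3g-3)!}{(24\pi^2)^{3g-3}}\,V_g ,
\end{equation}
and the canonical volume satisfies
\begin{equation}\label{eq:cor2}
\vol(K)\sim
\exp\left(-\int_0^{2\pi\sqrt{11/13}}\frac{\cosh\ell-1}{\ell}\,d\ell\right)
\Big(\frac{13}{24\pi^2}\Big)^{3g-3}(3g-3)!\,V_g .
\end{equation}
\end{cor}

The exponential factor in \eqref{eq:cor1} is $11.44\ldots$, and the one in \eqref{eq:cor2} is about $e^{-33.9}$. We do not estimate the rate of convergence, and we use the constant $C_{MZ}$ as it is given in \cite{MZ}.

\subsection{The geometric meaning of the limit}

For $t\ge0$ we have
\begin{equation}\label{eq:Lambda}
\Lambda(t)=\int_0^{2\pi\sqrt t}\frac{\cosh\ell-1}{\ell}\,d\ell .
\end{equation}
By a theorem of Mirzakhani and Petri \cite{MP}, $e^{-\Lambda(t)}$ is the limiting probability that a random hyperbolic surface has no closed geodesic shorter than $2\pi\sqrt t$. The proof explains this coincidence in three steps.
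\begin{itemize}
\item A section of $k\kappa$ that vanishes to order $kt$ along $\delta_0$ is exponentially small at a typical surface carrying such a geodesic. This gives the upper bound.
\item The same upper bound holds with two marked points. Each point contributes a determinant that converges to the product in \eqref{eq:SLambda}.
\item The derivative of the volume in genus $g$ is bounded by a volume on $\Mbar_{g-1,2}$, with equal weights at the two points. Thus the upper bound with two points gives the matching lower bound.
\end{itemize}

Several of these ideas have a history. Counting the conditions imposed by vanishing along the boundary is Tai's method for the moduli space of abelian varieties \cite{Tai}. The use of the maximum principle to restrict the vanishing order of a modular form goes back to Siegel; see \cite{PY}. That sections vanishing along a divisor avoid a definite region around it is the theme of the theory of partial Bergman kernels \cite{Ber,RS}. We also use Tian's peak sections \cite{Tian} and Wolpert's curvature formulas \cite{W3}.

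\begin{rem}
The limit in Theorem~\ref{thm:main} is positive, so all these classes are big for large $g$. In particular, the slopes of effective divisors have no positive lower bound independent of $g$, contrary to an expectation going back to \cite{HMo}. Our subject here is the exact value of the volume.
\end{rem}

\subsection{Organization of the paper}

Section~\ref{sect:geom} collects the known results that we use on volumes of divisors and on random surfaces. In Section~\ref{sect:nef} we treat the nef range, which contains \eqref{eq:degree}, and show that the separating boundary divisors are negligible. The determinant attached to a marked point is estimated in Section~\ref{sect:curv}. In Section~\ref{sect:plumb} we count the sections that are lost by vanishing along $\delta_0$. The proof of the main theorem is completed in Section~\ref{sect:proof}.

\section{Geometry of the boundary and Weil-Petersson volumes}
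\label{sect:geom}

We work with the stack $\Mbar_{g,n}$ over $\mathbb C$, and follow the conventions of \cite{ACG}. Let $\Psi=\psi_1+\dots+\psi_n$, let $\delta$ be the total boundary class, and let $\delta_0$ be the class of curves with a non-separating node. The class $\kappa=\kappa_1$ is ample, the classes $\lam$ and $\psi_i$ are nef, and
\begin{equation}\label{eq:Mumford}
12\lam=\kappa-\Psi+\delta .
\end{equation}
Under a gluing map, each of $\kappa$ and $\lam$ pulls back to the sum of the corresponding classes of the factors. For $g\ge2$, level structures and resolution of singularities give a smooth projective variety $Y$ with a surjective morphism
\begin{equation}\label{eq:Y}
Y\longrightarrow\Mbar_{g,n}
\end{equation}
that is finite and \'etale over $\cM_{g,n}$. We denote the inverse image of $\cM_{g,n}$ by $Y^\circ$.

\begin{Def}
Let $D$ be a real divisor class on a moduli stack of stable curves, or on a product of such stacks, of dimension $d$. Its volume is the volume of its pull-back to any generically finite projective cover, divided by the degree of the cover. The \textbf{normalized volume} is $\nu(D)=\vol(D)/d!$.
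\end{Def}

For $\Mbar_g$ with $g\ge3$ this volume agrees with the one on the coarse space. We write $D\le D'$ if $D'-D$ is pseudo-effective. The function $\nu$ is continuous and monotone for this order, and $\nu(D)=\int e^D$ if $D$ is nef \cite{Laz}.

\begin{lem}\label{lem:restrict}
Let $E$ be an irreducible boundary divisor of $\Mbar_{g,n}$, and $\xi$ its gluing map, of degree $q\in\{1,2\}$. For every class $D$ and every $s\ge0$,
\begin{equation}\label{eq:restrict}
0\le\nu(D)-\nu(D-sE)\le\frac1q\int_0^s\nu\big(\xi^*(D-uE)\big)\,du .
\end{equation}
\end{lem}

\begin{proof}
On a smooth projective variety of dimension $d$, the volume is $C^1$ on the big cone. Its derivative at $D$ in the direction of a prime divisor $F$ is $d$ times the restricted volume, hence at most $d\cdot\vol(D|_F)$ \cite{BFJ,LM}. We apply this to the components of the pull-back of $E$ to a cover. The components that do not dominate $E$ contribute zero. The degrees over $E$ of the others, counted with multiplicity, add up to the degree of the cover. Since the volume is continuous and vanishes outside the big cone, integration in $u$ gives \eqref{eq:restrict}.
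\end{proof}

Let us define
$$
Z_{g,n}(y_1,\dots,y_n)=\int_{\Mbar_{g,n}}e^{\kappa+\sum y_i\psi_i},
\qquad Z_{g,n}=Z_{g,n}(0,\dots,0),\qquad Z_g=Z_{g,0}.
$$
The Weil-Petersson volume with boundary lengths $2\pi\sqrt{y_i}$ is $(2\pi^2)^{3g-3+n}Z_{g,n}(y_1,\dots,y_n)$ \cite{Mir1}. We write $V_{g,n}$ for its value at $y_i=0$.

\begin{thm}[\cite{Mir2,MZ,MP}]\label{thm:WP}
Fix $n\ge0$.
\begin{enumerate}
\item We have $V_{g,n}\sim C_{MZ}\,(2g-3+n)!\,(4\pi^2)^{2g-3+n}/\sqrt g$ as $g\to\infty$. In particular,
\begin{equation}\label{eq:ratios}
Z_{g-1,n+2}\sim2\pi^2Z_{g,n},\qquad Z_{g,n+1}\sim2(2g-2)Z_{g,n}.
\end{equation}
\item Each coefficient of the polynomial $Z_{g,n}(y_1,\dots,y_n)/Z_{g,n}$ lies between $0$ and the corresponding coefficient of $\prod_iS(y_i)$, and converges to the latter as $g\to\infty$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:graphs}
Fix $n$ and $k$. The sum of $\prod_vZ_{g_v,n_v}$ over all stable graphs of type $(g,n)$ with $k$ edges and at least two vertices is $O(Z_{g,n}/g)$.
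\end{lem}

\begin{proof}
Put $\chi_v=2g_v-2+n_v\ge1$, so that $\sum_v\chi_v=\chi:=2g-2+n$. The valences are bounded, and only a bounded number of graphs share the same list $(\chi_v)$. By Theorem~\ref{thm:WP}, $V_{g_v,n_v}$ is comparable to $(4\pi^2)^{\chi_v}\Gamma(\chi_v-\frac12)$. The log-convexity of $\Gamma$ gives
$$
\sum_{a=1}^{\chi-1}\Gamma(a-\tfrac12)\,\Gamma(\chi-a-\tfrac12)=O\big(\Gamma(\chi-\tfrac32)\big),
$$
because every term other than the first and the last is $O(\Gamma(\chi-\frac52))$. The assertion follows by induction on the number of vertices.
\end{proof}

A \textbf{random surface} of genus $g$ is a point of $\cM_g$ distributed according to the normalized Weil-Petersson measure.

\begin{thm}\label{thm:random}
Fix $t,w>0$, and let $g\to\infty$.
\begin{enumerate}
\item The number of unoriented primitive closed geodesics of length at most $2\pi\sqrt t$ on a random surface converges in law to a Poisson variable of mean $\Lambda(t)$ \cite{MP}.
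\item With probability tending to $1$, each of these geodesics is simple, its $w$-neighborhood is an embedded annulus \cite{MT}, and it is non-separating \cite{Mir2}.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:BS}
Fix $R>0$. A point of injectivity radius at most $R$ lies near a closed geodesic of length at most $2R$, at a distance bounded in terms of $R$ and the systole. By (1), the number of these geodesics and the inverse of the systole are bounded in probability. Hence so is the area of the set of such points.
\end{rem}

\section{The boundary expansion in the nef range}
\label{sect:nef}

For $0\le s\le1$ we consider the nef class
$$
A_s=(1-s)\kappa+12s\lam=\kappa+s(\delta-\Psi)
$$
on $\Mbar_{h,n}$. Our first lemma says that its volume is comparable to that of $\kappa$.

\begin{lem}\label{lem:KT}
Fix $n\ge0$ and $y\ge0$. There are constants $c_h$, with $c_h\to e^{\pi^2}$ as $h\to\infty$, such that
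$$
\int_{\Mbar_{h,n}}e^{A_s+y\Psi}\le c_h\,S(y)^n\,Z_{h,n},\qquad0\le s\le1 .
$$
\end{lem}

\begin{proof}
We may assume that $d=3h-3+n>0$. Put $B=\kappa+y\Psi$ and $B'=A_s+y\Psi$. Then $B$ is ample, $B'$ is nef, and $B'\cdot B^{d-1}\le B^d+\delta\cdot B^{d-1}$. The Khovanskii-Teissier inequality \cite{Laz} gives
$$
\frac{(B')^d}{B^d}\le\left(\frac{B'\cdot B^{d-1}}{B^d}\right)^d
\le\exp\left(\frac{\int\delta\,e^B}{\int e^B}\right)=:c_h .
$$
By Theorem~\ref{thm:WP} and Lemma~\ref{lem:graphs},
$$
\int\delta\,e^B=\tfrac12Z_{h-1,n+2}(y,\dots,y,0,0)+O(Z_{h,n}/h)\sim\pi^2\int e^B ,
$$
and $\int e^B\le S(y)^nZ_{h,n}$.
\end{proof}

\begin{prop}\label{prop:nef}
For $0\le s\le1$ we have $\nu(\kappa+s\delta)/Z_g\to e^{-\Lambda(-s)}$ on $\Mbar_g$.
\end{prop}

\begin{proof}
Put $p_g(s)=Z_g^{-1}\int e^{\kappa+s\delta}$. The self-intersection formula for the boundary \cite{ACG} takes the form
\begin{equation}\label{eq:expdelta}
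e^{z\delta}=\sum_G\frac1{|\Aut G|}\,(\xi_G)_*\prod_{\text{edges}}\int_0^ze^{-u(\psi+\psi')}\,du ,
\end{equation}
where $G$ runs over the stable graphs of genus $g$, $\xi_G$ is the gluing map, and $\psi,\psi'$ belong to the two halves of an edge.

The coefficient of $z^j$ in \eqref{eq:expdelta} involves only graphs with at most $j$ edges. For each of them it is a polynomial in the $\psi$-classes, whose coefficients are bounded in absolute value by those of $\prod_ve^{\Psi_v}$. Since $A_s$ and the $\psi$-classes are nef, we obtain
$$
\frac{|p_g^{(j)}(s)|}{j!}\le\frac1{Z_g}\sum_{G:\ \le j\text{ edges}}\frac1{|\Aut G|}\prod_v\int_{\Mbar_{g_v,n_v}}e^{A_s+\Psi},
\qquad0\le s\le1 .
$$
Fix $j$. By Lemmas~\ref{lem:graphs} and~\ref{lem:KT}, the graphs with more than one vertex contribute $O(1/g)$. The graph with one vertex and $k$ loops has $2^kk!$ automorphisms, and $Z_{g-k,2k}/Z_g\to(2\pi^2)^k$. Therefore,
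$$
\limsup_{g\to\infty}\ \max_{0\le s\le1}\frac{|p_g^{(j)}(s)|}{j!}
\le e^{\pi^2}\sum_{k\ge0}\frac{\big(\pi^2S(1)^2\big)^k}{k!},
$$
and this bound is independent of $j$. By the Arzel\`a-Ascoli theorem, every subsequence of $(p_g)$ has a further subsequence that converges in $C^\infty([0,1])$, and the bound shows that the limit is real analytic.

It remains to find the Taylor series of such a limit at $s=0$. We integrate \eqref{eq:expdelta} against $e^\kappa/Z_g$. In each coefficient only the graphs with one vertex survive, and Theorem~\ref{thm:WP} gives
$$
\sum_{k\ge0}\frac{(2\pi^2)^k}{2^kk!}\left(\int_0^zS(-u)^2\,du\right)^k=e^{-\Lambda(-z)} .
$$
Hence every limit is $e^{-\Lambda(-s)}$.
\end{proof}

\begin{prop}\label{prop:sep}
Fix $M>0$. Uniformly for $0\le b_i\le M$,
$$
\nu\Big(12\lam-\sum_{i\ge0}b_i\delta_i\Big)=\nu(12\lam-b_0\delta_0)+O(Z_g/g).
$$
\end{prop}

\begin{proof}
We subtract the divisors $b_i\delta_i$, $i\ge1$, one at a time, using Lemma~\ref{lem:restrict}. Let $\xi_i:\Mbar_{i,1}\times\Mbar_{g-i,1}\to\Mbar_g$ be the gluing map. The classes $\xi_i^*\delta_j$ for $j\ne i$, and $\xi_i^*\delta_i+\psi+\psi'$, are effective. So every class to be restricted is at most the sum of the classes $12\lam+M\psi$ of the two factors. By Lemma~\ref{lem:KT} with $s=1$, the $i$-th step changes $\nu$ by at most $CZ_{i,1}Z_{g-i,1}$, where $C$ depends only on $M$. The sum over $i$ is $O(Z_g/g)$ by Lemma~\ref{lem:graphs}.
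\end{proof}

\section{The curvature of the universal curve and the sine product}
\label{sect:curv}

Outside the nef cone, intersection numbers do not compute the volume, and we turn to Hermitian metrics. We write $dd^c=\frac i{2\pi}\partial\bar\partial$. A metric with local weight $\varphi$ gives the local frame the squared norm $e^{-\varphi}$, and has curvature form $dd^c\varphi$.

Let $h\ge2$. The hyperbolic metrics $\rho|dz|^2$ on the fibers of the universal curve over $\cM_h$ define a metric with weight $\log\rho$ on the relative canonical bundle. Its curvature form $e$ restricts to $dA/2\pi$ on each fiber $X$, where $dA$ is the hyperbolic area form. A tangent vector is called \textbf{horizontal} if it is $e$-orthogonal to the fiber. Let $\Delta\ge0$ be the Laplacian of $X$, and put $\mathcal R=2(\Delta+2)^{-1}$.

\begin{thm}[Wolpert \cite{W1,W2,W3}; see also \cite{Sch}]\label{thm:Wolpert}
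In a holomorphic family with parameter $\tau$, let $\mu$ be the harmonic Beltrami differential that represents $\partial/\partial\tau$. Then
\begin{equation}\label{eq:Wolpert}
e\big|_{\mathrm{hor}}=\frac{\mathcal R(|\mu|^2)}{2\pi}\,i\,d\tau\wedge d\bar\tau,
\qquad
\omega:=\int_Xe^2=\frac{\int_X|\mu|^2dA}{2\pi^2}\,i\,d\tau\wedge d\bar\tau .
\end{equation}
The form $2\pi^2\omega$ is the Weil-Petersson form. Moreover, $\omega$ is the curvature of a metric on the $\mathbb Q$-line bundle $\kappa$ that is smooth on $\cM_h$ and continuous on $\Mbar_h$.
\end{thm}

Let $\pi:\Mbar_{h,n}\to\Mbar_h$ be the forgetful map, and $K_i$ the pull-back of $\psi$ from $\Mbar_{h,1}$ under the map that keeps only the $i$-th point. For a rational number $x>0$, the class
\begin{equation}\label{eq:P}
P=\pi^*\kappa+x(K_1+\dots+K_n)
\end{equation}
carries a metric whose curvature on $\cM_{h,n}$ is the K\"ahler form
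$$
\Omega=\omega+x(e_1+\dots+e_n).
$$
The weights of this metric are locally bounded above on $\Mbar_{h,n}$. For $\kappa$ this follows from continuity. For $K_i$ it follows from the Schwarz lemma, applied to a fixed disc near a smooth point of a fiber, and to the annuli $\{uv=\zeta,\ |u|,|v|<1\}$ with the frame $du/u$ near a node.

\begin{Def}
For $p\in X$, the \textbf{curvature operator} $T_p$ is the positive Hermitian operator on $H^0(X,K_X^{2})$ defined by
$$
\langle T_p\phi,\phi\rangle=\pi\,\mathcal R(|\phi|^2)(p).
$$
Here $|\phi|$ is the pointwise hyperbolic norm, and $\langle\phi,\phi\rangle=\int_X|\phi|^2dA$.
\end{Def}

By \eqref{eq:Wolpert}, $T_p$ represents the horizontal part of $e$ with respect to $\omega$. Splitting the tangent space of $\cM_{h,n}$ into its horizontal and vertical parts, we find, with $d=3h-3+n$,
\begin{equation}\label{eq:density}
\frac{\Omega^d}{d!}=x^n\det\Big(1+x\sum_{i=1}^nT_{p_i}\Big)\,\sigma,
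\qquad
\sigma=\frac{\omega^{3h-3}}{(3h-3)!}\prod_{i=1}^n\frac{dA(p_i)}{2\pi}.
\end{equation}
The measure $\sigma$ has total mass $(2h-2)^nZ_h$. After normalization it is the law of a random surface with $n$ independent uniform points.

\begin{lem}\label{lem:det}
Given $n$, $x>0$ and $\eps>0$, there is an $R_0$ with the following property. If the balls of radius $R\ge R_0$ around $p_1,\dots,p_n$ in a closed hyperbolic surface $X$ are embedded and disjoint, then
$$
x^n\det\Big(1+x\sum_iT_{p_i}\Big)\ge(1-\eps)\big(2S(x-1)\big)^n .
$$
\end{lem}

\begin{proof}
We first calculate on the unit disc, with $p=0$ and $r=|z|^2$. The kernel of $\pi\mathcal R$ with pole at $0$ is the positive Legendre function
$$
Q(r)=\frac{1+r}{2(1-r)}\log\frac1r-1 .
$$
Let $\phi_j$, $j\ge2$, be the multiple of $z^{j-2}dz^2$ of norm $1$. These differentials are orthogonal with respect to every radial weight, and $|\phi_j|^2dA$ is proportional to $r^{j-2}(1-r)^2\,dr\,d\arg z$. We have
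$$
\int_0^1r^{j-2}(1-r)^2dr=\frac2{j(j^2-1)},\qquad
\frac12\int_0^1r^{j-2}(1-r^2)\log\frac1r\,dr=\frac{2j}{(j^2-1)^2}.
$$
Hence $\int Q\,|\phi_j|^2dA=1/(j^2-1)$. By \eqref{eq:SLambda},
\begin{equation}\label{eq:product}
x\prod_{j\ge2}\Big(1+\frac x{j^2-1}\Big)=2S(x-1).
\end{equation}
We can therefore choose an integer $J$, and a bounded radial function $0\le q\le Q$ with compact support, such that the numbers $\alpha_j=\int q\,|\phi_j|^2dA$ satisfy
$$
\Big(x\prod_{j=2}^J(1+x\alpha_j)\Big)^n>(1-\eps)\big(2S(x-1)\big)^n .
$$

Now let $\chi_R$ be a cutoff function with bounded gradient, supported in the ball of radius $R$ and equal to $1$ on the ball of radius $R-1$. We place $\chi_R\phi_j$, $2\le j\le J$, in each of the $n$ balls of $X$. Since $\phi_j$ is square integrable, $\|\bar\partial(\chi_R\phi_j)\|\to0$ as $R\to\infty$. The bundle $K_X$ has constant positive curvature, so H\"ormander's estimate for $K_X\otimes K_X$ holds with a constant independent of $X$. It gives holomorphic differentials $\phi_{ij}$ on $X$ whose $L^2$-distance from the cut off ones tends to $0$, uniformly in $X$.

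The Gram matrix of the $\phi_{ij}$ tends to the identity. If $q_i$ denotes the function $q$ placed in the $i$-th ball, then the matrix of the bounded Hermitian form $\sum_i\int_Xq_i|\phi|^2dA$ on these vectors tends to the diagonal matrix in which each $\alpha_j$ occurs $n$ times. The kernel of $\pi\mathcal R$ on $X$ is the sum of the translates of $Q$ under the deck group. Hence this form is at most $\sum_i\langle T_{p_i}\phi,\phi\rangle$. The min-max principle completes the proof.
\end{proof}

\begin{rem}
The right-hand side of \eqref{eq:product} is exactly the factor by which a marked point of weight $y=x-1$ multiplies the total volume in Theorem~\ref{thm:WP}, apart from the area $2h-2$. For this reason a lower bound for the determinant is all we need.
\end{rem}

\section{Plumbing discs and sections vanishing along the boundary}
\label{sect:plumb}

The annulus $\{0\le\operatorname{Im}w\le a\}/\mathbb Z$ is said to have modulus $a$.

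\begin{Def}
A point $(X,p_1,\dots,p_n)\in\cM_{h,n}$ is \textbf{$(a,R)$-thin} if $X$ contains a closed annulus $A$ of modulus $a$, with real analytic boundary and non-separating core, such that the balls of radius $R$ around the $p_i$ are embedded, disjoint from each other, and disjoint from $A$.
\end{Def}

Such a point lies on a holomorphic disc that meets $\delta_0$. In the coordinates $u=e^{2\pi iw}$ and $v=e^{2\pi i(ia-w)}$, we have $A=\{uv=e^{-2\pi a},\ |u|,|v|\le1\}$. We replace it with
$$
A_\tau=\{uv=\zeta,\ |u|,|v|\le1\},\qquad\zeta=e^{2\pi i\tau},\quad\tau=\tau_1+i\tau_2,
$$
and leave the rest of $X$ unchanged. This is the usual \textbf{plumbing family} $X_\tau$ of stable pointed curves over the disc $|\zeta|<1$. It passes through $X$ at $\tau=ia$, and $\zeta$ is a local equation of $\delta_0$.

\begin{lem}\label{lem:disc}
Let $\rho_\tau(p_i)$ be the hyperbolic density of $X_\tau$ in a fixed coordinate at $p_i$. On the plumbing family we have
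\begin{equation}\label{eq:discbounds}
\omega\le\frac{d\tau_1\wedge d\tau_2}{2\tau_2^3},
\qquad
\rho_\tau(p_i)\le\coth^2(R/2)\,\rho_{ia}(p_i).
\end{equation}
\end{lem}

\begin{proof}
Write $A_\tau=\{0\le\eta\le\tau_2\}/\mathbb Z$, where $\eta=\operatorname{Im}w$. Let $F(0)=0$ and $F'(\eta)=\frac2{\tau_2}\sin^2(\pi\eta/\tau_2)$, so that $F(\tau_2)=1$. The map $w\mapsto w+\epsilon F(\eta)$, extended by the identity, sends $X_\tau$ to $X_{\tau+\epsilon}$. Thus $\partial/\partial\tau$ is represented by the Beltrami coefficient $\frac i2F'(\eta)$, supported on $A_\tau$. The harmonic representative $\mu$ has the least $L^2$-norm in its class. By the Schwarz lemma, the metric of $X_\tau$ is at most the complete hyperbolic metric of the interior of $A_\tau$. Hence
$$
\int_{X_\tau}|\mu|^2dA\le\int_0^{\tau_2}\frac{\sin^4(\pi\eta/\tau_2)}{\tau_2^2}\cdot\frac{\pi^2}{\tau_2^2\sin^2(\pi\eta/\tau_2)}\,d\eta=\frac{\pi^2}{2\tau_2^3}.
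$$
The first inequality now follows from \eqref{eq:Wolpert}. The second is the Schwarz lemma for the ball of radius $R$ around $p_i$ in $X$, which embeds conformally in every $X_\tau$.
\end{proof}

\begin{thm}\label{thm:loss}
Let $x,t>0$ be rational numbers. Suppose that $a>a'>0$ and $R>0$ satisfy
\begin{equation}\label{eq:c}
c:=4\pi(a-a')\Big(t-\frac1{4a'^2}\Big)-2nx\log\coth(R/2)>0 .
\end{equation}
Then for every $h\ge2$ and every Borel set $U\subset\cM_{h,n}$ of $(a,R)$-thin points, the class \eqref{eq:P} satisfies
$$
\nu(P)-\nu(P-t\delta_0)\ge\int_U\frac{\Omega^d}{d!}.
$$
\end{thm}

\begin{proof}
We pull everything back to the cover $Y$ of \eqref{eq:Y}, and take $k$ large and divisible. Let $H_k$ be the space of square integrable holomorphic sections of $K_Y+kP$ on $Y^\circ$. Since the weights are locally bounded above, these sections extend to $Y$. Let $H_k'\subset H_k$ be the subspace of sections that vanish along the divisor $kt\delta_0$. The sums of $|s_j|^2$ over orthonormal bases of $H_k$ and $H'_k$ are volume forms $\beta_k\ge\beta_k'$ on $Y^\circ$, and
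\begin{equation}\label{eq:codim}
\int_{Y^\circ}(\beta_k-\beta_k')=\dim H_k/H_k'\le h^0(K_Y+kP)-h^0\big(K_Y+k(P-t\delta_0)\big).
\end{equation}
A fixed twist does not affect the volume. Hence the right-hand side, divided by $k^d$ and by the degree of the cover, tends to $\nu(P)-\nu(P-t\delta_0)$. By Fatou's lemma it suffices to prove that, pointwise,
\begin{equation}\label{eq:two}
\liminf_{k\to\infty}k^{-d}\beta_k\ge\frac{\Omega^d}{d!}\ \text{ on }Y^\circ,
\qquad
\lim_{k\to\infty}\beta_k'=0\ \text{ over }U .
\end{equation}

The first assertion is the standard peak section estimate \cite{Tian}. At a given point choose coordinates and a frame in which the weight is $|z|^2+O(|z|^3)$. Multiply $dz_1\wedge\dots\wedge dz_d$ by the $k$-th power of the frame and by a fixed cutoff function with small support. With respect to the Lebesgue measure, the result has squared norm $(1+o(1))(\pi/k)^d$, and its $\bar\partial$ has exponentially small norm. The H\"ormander-Demailly estimate \cite{Dem} on an affine neighborhood in $Y^\circ$ corrects it to an element of $H_k$, with an error of exponentially small norm. The error is holomorphic near the point, so its value there is exponentially small as well. Since $\Omega^d/d!$ equals $\pi^{-d}$ times the Lebesgue measure at the point, the assertion follows.

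For the second assertion, fix a point of $Y^\circ$ over $U$. After a base change $\zeta=z^m$, its plumbing family lifts to a holomorphic map $f:\{|z|<1\}\to Y$ that sends a point $z_0$ with $|z_0|=e^{-2\pi a/m}$ to the given point. Put $r=e^{-2\pi a'/m}$. Let $s\in H_k'$ have norm $1$, and assume that $f^*s\ne0$. We trivialize $f^*K_Y$. On $f^*K_i$ we use the metric that is constant in the fixed coordinate at $p_i$ and agrees with the hyperbolic one at $z_0$. On $\kappa$ we keep the metric of Theorem~\ref{thm:Wolpert}. Let $v$ be the logarithm of the squared norm of $f^*s$ with respect to these choices.

The image of the circle $|z|=r$ is a compact subset of $Y^\circ$. The mean value inequality on balls of radius $1/k$ bounds the original squared norm of $s$ on it by $Ck^{2d}$, with $C$ independent of $k$ and $s$. By the second inequality of \eqref{eq:discbounds},
\begin{equation}\label{eq:circle}
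\max_{|z|=r}v\le2nxk\log\coth(R/2)+O(\log k).
\end{equation}
The section $f^*s$ vanishes at $0$ to order at least $mkt$. The metric of $\kappa$ is continuous, so its curvature has no mass at $0$. Hence the Poisson-Jensen formula gives
$$
v(z_0)\le\max_{|z|=r}v-mkt\,\mathcal G(0)+k\int_{|z|<r}\mathcal G\,f^*\omega,
\qquad
\mathcal G(z)=\log\left|\frac{r^2-\bar z_0z}{r(z-z_0)}\right|^2 .
$$
The function $\mathcal G$ is non-negative, and its mean on any circle around $0$ is at most $\mathcal G(0)=4\pi(a-a')/m$. By the first inequality of \eqref{eq:discbounds}, $f^*\omega$ is bounded on $|z|<r$ by a rotation invariant measure of total mass
$$
m\int_{a'}^\infty\frac{d\tau_2}{2\tau_2^3}=\frac m{4a'^2}.
$$
Together with \eqref{eq:circle}, this yields $v(z_0)\le-ck+O(\log k)$. Since $\beta_k'$ is pointwise the maximum of $|s|^2$ over the unit sphere of $H'_k$, it tends to $0$. This proves \eqref{eq:two}.
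\end{proof}

\section{The genus recursion and the limit of the volume}
\label{sect:proof}

We now combine the two preceding sections into a sharp upper bound.

\begin{prop}\label{prop:upper}
For $n\in\{0,2\}$ and all real $y,t\ge0$, we have on $\Mbar_{h,n}$
$$
\limsup_{h\to\infty}\frac{\nu(\kappa+y\Psi-t\delta_0)}{Z_{h,n}}\le S(y)^n\,e^{-\Lambda(t)} .
$$
\end{prop}

\begin{proof}
The case $t=0$ is contained in Theorem~\ref{thm:WP}. The left-hand side is non-decreasing in $y$ and non-increasing in $t$, so we may assume that $y$ and $t>0$ are rational. Put $x=1+y$, and let $P$ be as in \eqref{eq:P}.

We first replace $\kappa+y\Psi$ with $P$. For $n=0$ they are equal. For $n=2$, let $E\cong\Mbar_{h,1}$ be the divisor on which the two points lie on a rational tail. From $\psi_i=K_i+E$ and $\kappa=\pi^*\kappa+K_1+K_2+E$ we obtain
$$
\kappa+y\Psi=P+(1+2y)E .
$$
Since $E|_E=-\psi$, the restriction of $P+uE-t\delta_0$ to $E$ is at most $\kappa+(2x-1)\psi$ for $u\ge0$. Lemma~\ref{lem:restrict} and Theorem~\ref{thm:WP} show that removing $(1+2y)E$ changes the normalized volume by $O(Z_{h,1})=o(Z_{h,2})$. Thus in both cases
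\begin{equation}\label{eq:reduce}
\nu(\kappa+y\Psi-t\delta_0)=\nu(P-t\delta_0)+o(Z_{h,n}),
\qquad
\nu(P)\le S(y)^nZ_{h,n}.
\end{equation}

Fix $\eps>0$ and $0<t'<t$, and choose
$$
\frac1{2\sqrt t}<a'<a<\frac1{2\sqrt{t'}} .
$$
Take $R$ so large that \eqref{eq:c} and the conclusion of Lemma~\ref{lem:det} hold. An embedded $w$-neighborhood of a simple geodesic of length $\ell$ has modulus $2\arctan(\sinh w)/\ell$, which tends to $\pi/\ell$ as $w\to\infty$. We can therefore fix $w$ so that this modulus exceeds $a$ whenever $\ell\le2\pi\sqrt{t'}$.

By Theorem~\ref{thm:random}, with probability $1-e^{-\Lambda(t')}+o(1)$, a random surface has a simple non-separating geodesic of length at most $2\pi\sqrt{t'}$ whose $w$-neighborhood is embedded. The $(w+R)$-neighborhood of this geodesic has bounded area, and so does a ball of radius $2R$. By Remark~\ref{rem:BS}, the conditions on the marked points then fail with probability $o(1)$. Hence there is a Borel set $U$ of $(a,R)$-thin points such that
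$$
\sigma(U)\ge\big(1-e^{-\Lambda(t')}-o(1)\big)(2h-2)^nZ_h .
$$
Theorem~\ref{thm:loss}, formula \eqref{eq:density} and Lemma~\ref{lem:det} give
$$
\nu(P)-\nu(P-t\delta_0)\ge(1-\eps)\big(2S(y)\big)^n\sigma(U).
$$
We have $2^n(2h-2)^nZ_h\sim Z_{h,n}$ by \eqref{eq:ratios}. In view of \eqref{eq:reduce}, the upper limit in question is at most
$$
S(y)^n\Big(1-(1-\eps)\big(1-e^{-\Lambda(t')}\big)\Big).
$$
We conclude by letting $\eps\to0$ and $t'\to t$.
\end{proof}

\begin{thm}\label{thm:limit}
For every $t\ge0$ we have $\nu(\kappa-t\delta_0)/Z_g\to e^{-\Lambda(t)}$ on $\Mbar_g$.
\end{thm}

\begin{proof}
The upper bound is the case $n=0$ of Proposition~\ref{prop:upper}. For the lower bound, consider the gluing map $\xi:\Mbar_{g-1,2}\to\Mbar_g$, which has degree $2$ onto its image. The class $\xi^*\delta_0$ is the sum of $\delta_0-\psi_1-\psi_2$ and an effective divisor. Hence
$$
\xi^*(\kappa-u\delta_0)\le\kappa+u\Psi-u\delta_0,\qquad u\ge0,
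$$
and Lemma~\ref{lem:restrict} gives the recursive inequality
\begin{equation}\label{eq:recursion}
1-\frac{\nu(\kappa-t\delta_0)}{Z_g}\le\frac{Z_{g-1,2}}{2Z_g}\int_0^t\frac{\nu(\kappa+u\Psi-u\delta_0)}{Z_{g-1,2}}\,du ,
\end{equation}
where the volume under the integral is taken on $\Mbar_{g-1,2}$. The factor in front tends to $\pi^2$, and the integrand is at most $S(u)^2$. We apply Fatou's lemma and the case $n=2$ of Proposition~\ref{prop:upper}, with both parameters equal to $u$. The upper limit of the right-hand side of \eqref{eq:recursion} is at most
$$
\int_0^t\pi^2S(u)^2e^{-\Lambda(u)}\,du=\int_0^t\Lambda'(u)\,e^{-\Lambda(u)}\,du=1-e^{-\Lambda(t)} .
$$
This is the required lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $M\ge1$. By Proposition~\ref{prop:sep}, the coefficients $b_i$ with $i\ge1$ can be replaced with any values in $[0,M]$, at the cost of a uniform error $O(1/g)$.

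If $b_0\le1$, we take all of them equal to $b_0$. The class becomes $\kappa+(1-b_0)\delta$, and Proposition~\ref{prop:nef} applies. If $b_0\ge1$, we take all of them equal to $1$. The class becomes $\kappa-(b_0-1)\delta_0$, and Theorem~\ref{thm:limit} applies.

Thus $\nu(12\lam-b_0\delta_0)/Z_g$ converges to $e^{-\Lambda(b_0-1)}$ for each $b_0$. These functions of $b_0$ are monotone and the limit is continuous, so the convergence is uniform on $[0,M]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The class $\lam$ is nef, and the substitution $u=-(\theta/2\pi)^2$ in \eqref{eq:SLambda} gives
$$
-\Lambda(-1)=\int_0^{2\pi}\frac{1-\cos\theta}\theta\,d\theta .
$$
So \eqref{eq:cor1} follows from \eqref{eq:kappa} and the case $b_i=0$ of the main theorem. By \eqref{eq:K}, the class $\frac{12}{13}K$ has $b_1=\frac{36}{13}$, and $b_i=\frac{24}{13}$ for $i\ne1$. Here $b_0-1=\frac{11}{13}$, and \eqref{eq:cor2} follows from \eqref{eq:Lambda}.
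\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} E.~Arbarello, M.~Cornalba, and P.~A.~Griffiths, \emph{Geometry of algebraic curves, Vol.~II}, Springer, 2011.

\bibitem{Ber} R.~Berman, \emph{Bergman kernels and equilibrium measures for ample line bundles}, arXiv:0704.1640.

\bibitem{BFJ} S.~Boucksom, C.~Favre, and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem{Dem} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{EH} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem{EO} B.~Eynard and N.~Orantin, \emph{Weil-Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models}, arXiv:0705.3600.

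\bibitem{Fab} C.~Faber, \emph{Algorithms for computing intersection numbers on moduli spaces of curves, with an application to the class of the locus of Jacobians}, in New trends in algebraic geometry, Cambridge Univ. Press, 1999, 93--109.

\bibitem{FJP} G.~Farkas, D.~Jensen, and S.~Payne, \emph{The Kodaira dimensions of $\Mbar_{22}$ and $\Mbar_{23}$}, arXiv:2005.00622.

\bibitem{FV} G.~Farkas and A.~Verra, \emph{The moduli space of curves of genus 16 is uniruled}, arXiv:2610.12364.

\bibitem{Gru} S.~Grushevsky, \emph{The degree of the Jacobian locus and the Schottky problem}, arXiv:math/0403009.

\bibitem{HMo} J.~Harris and I.~Morrison, \emph{Slopes of effective divisors on the moduli space of stable curves}, Invent. Math. \textbf{99} (1990), 321--355.

\bibitem{HMu} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--86.

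\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem{Mir1} M.~Mirzakhani, \emph{Weil-Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. \textbf{20} (2007), 1--23.

\bibitem{Mir2} M.~Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013), 267--300.

\bibitem{MP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. \textbf{94} (2019), 869--889.

\bibitem{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. \textbf{25} (2015), 1258--1289.

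\bibitem{MT} L.~Monk and J.~Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022), 18154--18185.

\bibitem{PY} C.~Poor and D.~S.~Yuen, \emph{Linear dependence among Siegel modular forms}, Math. Ann. \textbf{318} (2000), 205--234.

\bibitem{RS} J.~Ross and M.~Singer, \emph{Asymptotics of partial density functions for divisors}, J. Geom. Anal. \textbf{27} (2017), 1803--1854.

\bibitem{Sch} G.~Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. \textbf{190} (2012), 1--56.

\bibitem{Tai} Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem{Tian} G.~Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. \textbf{32} (1990), 99--130.

\bibitem{W1} S.~Wolpert, \emph{On the homology of the moduli space of stable curves}, Ann. of Math. \textbf{118} (1983), 491--523.

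\bibitem{W2} S.~Wolpert, \emph{On obtaining a positive line bundle from the Weil-Petersson class}, Amer. J. Math. \textbf{107} (1985), 1485--1507.

\bibitem{W3} S.~Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986), 119--145.

\end{thebibliography}

\end{document}
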